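\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\al}{\alpha}\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\cW}{\mathcal W}\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cI}{\mathcal I}\newcommand{\cE}{\mathcal E}
\newcommand{\ex}{\mathrm e}\newcommand{\Id}{\mathrm{Id}}\newcommand{\oG}{\overline G}
\newcommand{\CG}{\operatorname{C_G}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\NN}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmq}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
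\numberwithin{equation}{section}
\newcounter{para}[section]
\newcommand{\para}{\medskip\stepcounter{para}\noindent\textbf{\thesection.\arabic{para}}\ \ }

\begin{document}

\title{The optimal exponent for wandering domains\\
in analytic and Gevrey near-integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an exact symplectic perturbation, of size $\eps$ in the Gevrey class of exponent $\al\ge1$, of a convex integrable diffeomorphism of $\T^n\times\R^n$, $n\ge2$. Lazzarini, Marco and Sauzin bounded the measure of its wandering sets in a given bounded region by $\exp(-c\,\eps^{-1/(2n\al)})$. For $\al>1$ they built wandering domains of Gromov capacity at least $\exp(-C\eps^{-1/(2(n-1)(\al-1))})$, and they asked for the optimal exponent. We improve both estimates and show that this exponent is
\[ a=\frac1{2(n-1)\al} \]
for all $n\ge2$ and $\al\ge1$, for the measure as well as for the capacity.

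The upper bound comes from a Nekhoroshev theorem with stability time $\exp(c\,\eps^{-a})$. Such a time was known only for analytic systems, and only with an arbitrarily small loss in the exponent. The lower bound comes from maps defined by trigonometric potentials, which have wandering sets of measure at least $\exp(-C\eps^{-a})$. A doubly exponentially small correction gives them a wandering symplectic ball obeying the same bound.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\para Let $\A^n=\T^n\times\R^n$, with angle-action coordinates $(\theta,r)$, and let $\Phi^h(\theta,r)=(\theta+\nabla h(r),r)$, where $h$ is strictly convex. A set $\cW$ is \emph{wandering} for a diffeomorphism $\Psi$ if $\Psi^k(\cW)\cap\cW=\emptyset$ for all $k\neq0$. It is a \emph{wandering domain} if it is also open and connected. The measurable wandering sets of $\Phi^h$ are negligible. We want to know how large they can become after an exact symplectic perturbation of size~$\eps$.

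This problem was formulated by Lazzarini, Marco and Sauzin \cite{LMS}. In the Gevrey class $G^\al$ they obtained upper and lower bounds of the form $\exp(-\mathrm{const}\cdot\eps^{-b})$, with the respective exponents
\[ b=\frac1{2n\al}\quad(\al\ge1),\qquad b=\frac1{2(n-1)(\al-1)}\quad(\al>1). \]
They left two questions open \cite[\S1.4]{LMS}: can the two exponents be made equal, and are there analytic examples, possibly with wandering sets that are not open? We answer both positively. The common exponent is
\begin{equation}\label{eq:a}
a=\frac1{2(n-1)\al}.
\end{equation}

\para Upper bounds are a matter of long-time stability of the actions. We quote all exponents for maps of $\A^n$, which correspond to flows with $n+1$ degrees of freedom.

After Nekhoroshev's theorem \cite{Nek}, the time exponent $\frac1{2(n+1)}$ was reached for analytic quasi-convex systems by Lochak and Neishtadt \cite{L,LN} and by P\"oschel \cite{P93}. Its Gevrey counterpart $\frac1{2(n+1)\al}$ is due to Marco and Sauzin \cite{MS02}. Resonant orbits are more stable than the others. Bounemoura and Marco \cite{BM} noticed that a drifting orbit must cross a simple resonance, and obtained $\frac1{2n\al}$; this is the exponent used in \cite{LMS}. J.~Zhang and K.~Zhang \cite{ZZ} then showed that a fast orbit must even pass near a double resonance. For analytic systems, this gave every exponent \emph{strictly smaller} than $\frac1{2(n-1)}$. We know of no improvement on \cite{BM} for $\al>1$, nor on \cite{ZZ} for $\al=1$.

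\para Lower bounds are a matter of Arnold diffusion \cite{A64}. Individual orbits which drift in a time $\exp(C\eps^{-a})$ were constructed by Bessi \cite{B96,B97} and K.~Zhang \cite{Z} for $\al=1$, and in \cite{MS02} for $\al>1$. The latter construction rests on Herman's synchronization mechanism: a bump function isolates one point of a long periodic orbit, and another degree of freedom is kicked each time this point is visited.

The same mechanism gave the first wandering domains \cite{MS04} and the estimates of \cite{LMS}. To carry a whole domain, these works use synchronizing functions which are locally constant near the orbit. This accounts for the factor $\al-1$ and excludes the analytic case.

\para Our stability result, \textbf{Theorem~\ref{thA}}, gives the exponent $a$ itself for every $\al\ge1$. As in \cite{ZZ}, we look for a double resonance along a drifting orbit. The difficulty is that the order of this resonance need not stay bounded as $\eps\to0$, and the stabilizing effect weakens with the order. We deal with it by an induction on scales $K_0\ll K_1\ll\cdots$, where $K_0$ does not depend on $\eps$.

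Suppose that an arc of the orbit crosses two resonances of order at most $K_j$ without meeting a double one. Then it contains a subarc which joins two distinct resonant zones and is otherwise non-resonant up to order $K_j$. Along this subarc, averaging reduces the perturbation by any prescribed power of $K_j$. This pays for the double resonances of the next scale. Moreover, the subarc has to cross two new resonances, which are integer combinations of those at its ends, so the argument can be repeated. It cannot be repeated forever on a finite time interval.

The examples of \textbf{Theorem~\ref{thC}} borrow three ingredients: Herman's synchronization, with the Fej\'er-type kernels of \cite{MS02}; the drifting elliptic point of a rescaled standard map \cite{MS04}; and the pendulum with a degenerate maximum of \cite{LMS}. The new steps are the following.
\begin{itemize}
\item[--] We give up exact synchronization. A trigonometric polynomial synchronizes the kicks up to any prescribed negative power of the period $q$, which is exponentially large.
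\item[--] We tune the kick so as to prescribe many Birkhoff invariants. The rescaled return map is then $\eta^2$-close to the time-$\eta$ map of a fixed integrable Hamiltonian with compact levels, where $\eta$ is any prescribed large negative power of $q$ (\textbf{Theorem~\ref{thD}}). The KAM theorem yields a wandering set of the right measure.
\item[--] By Neishtadt's averaging \cite{Nei}, the return map is $\ex^{-c/\eta}$-close to the time-one map of an autonomous Hamiltonian. This error is small enough to be removed by a Gevrey perturbation with exponentially small support. A whole ball then wanders.
\end{itemize}

\para Section~\ref{s1} contains the statements. The upper bounds are proved in Section~\ref{s2}. Section~\ref{s3} constructs the return map, and Section~\ref{s4} derives the lower bounds from it. The Gevrey calculus is collected in the appendix.

\section{Presentation of the results}\label{s1}

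\subsection{The stability time of near-integrable maps---Theorem~\ref{thA}}

We use the setting of \cite{LMS}. Let $\T=\R/\Z$, let $\overline B_R$ be the closed Euclidean ball of radius $R\le\infty$, and let $\A^n_R=\T^n\times\overline B_R$. A map is exact symplectic if it preserves $\sum r_i\,d\theta_i$ up to an exact form. For a Hamiltonian $H$, autonomous or not, $\Phi^H$ is its flow from time $0$ to time~$1$.

For $\al\ge1$ and $L>0$, the space $G^{\al,L}(\A^n_R)$ is defined by the norm
\[ \|f\|_{\al,L,R}=\sum_{\ell}\frac{L^{|\ell|\al}}{\ell!^\al}\,\|\partial^\ell f\|_{C^0(\A^n_R)} , \]
and likewise on $\overline B_R$, $\T^n$ or $\A^n_R\times\T$. The case $\al=1$ is the analytic one. The distance $\NN{\Psi-\Phi^h}_{\al,L,R}$ is the sum of the norms of the components of a lift of $\Psi-\Phi^h$, minimized over the lifts. Throughout, $n\ge2$ and $a$ is given by \eqref{eq:a}.

\begin{thm}[Stability at the optimal exponent]\label{thA}
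Let $\al\ge1$, $L>0$, $0<R<R_0<\infty$ and $0<\rho<R_0-R$. Let $h\in G^{\al,L}(\overline B_{R_0})$ have positive definite Hessian. There exist $\eps_*,c_*>0$ with the following property. If $\Psi\colon\A^n_{R_0}\to\A^n$ is exact symplectic and $\NN{\Psi-\Phi^h}_{\al,L,R_0}\le\eps\le\eps_*$, then the iterates $(\theta^{[k]},r^{[k]})$ of any point of $\A^n_R$ are defined and satisfy
\[ |r^{[k]}-r^{[0]}|\le\rho\qquad\text{for } |k|\le\exp(c_*\eps^{-a}). \]
\end{thm}

\subsection{The size of wandering sets---Theorems~\ref{thB} and~\ref{thC}}

Let $\mu$ be the Lebesgue measure. The Gromov capacity $\CG(\cW)$ is the supremum of $\pi\varrho^2$ over the radii $\varrho$ of the balls of $\R^{2n}$ which embed symplectically in $\cW$. Thus
\begin{equation}\label{eq:capvol}
\CG(\cW)^n\le n!\,\mu(\cW).
\end{equation}

\begin{thm}[Upper bounds]\label{thB}
Let $\al,L,R,R_0,h$ be as in Theorem~\ref{thA}. There exist $\eps_*,c_*>0$ such that, if $\Psi$ is an exact symplectic diffeomorphism of $\A^n$ with $\NN{\Psi-\Phi^h}_{\al,L,R_0}\le\eps\le\eps_*$, then every measurable wandering set $\cW\subset\A^n_R$ satisfies
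\[ \mu(\cW)\le\exp(-c_*\eps^{-a}). \]
\end{thm}

\begin{thm}[Lower bounds]\label{thC}
Let $\al\ge1$, $L>0$, $0<R<R_0<\infty$ and $h(r)=\frac12|r|^2$. There exists $C_*>0$ such that the following holds for every small enough $\eps>0$.
\begin{itemize}
\item[(i)] If $\al>1$, there is an exact symplectic diffeomorphism $\Psi$ of $\A^n$ with $\NN{\Psi-\Phi^h}_{\al,L,\infty}\le\eps$ which has a wandering domain $\cW\subset\A^n_R$ with $\CG(\cW)\ge\exp(-C_*\eps^{-a})$.
\item[(ii)] If $\al=1$, there is an exact symplectic diffeomorphism $\Psi$ of $\A^n$ with $\NN{\Psi-\Phi^h}_{1,L,\infty}\le\eps$ which has a compact wandering set $\cW\subset\A^n_R$ with $\mu(\cW)\ge\exp(-C_*\eps^{-a})$.
\item[(iii)] If $\al=1$, there is a real-analytic exact symplectic diffeomorphism $\Psi$ of $\A^n$ with $\NN{\Psi-\Phi^h}_{1,L,R_0}\le\eps$ which has a wandering domain $\cW\subset\A^n_R$ with $\CG(\cW)\ge\exp(-C_*\eps^{-a})$.
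\end{itemize}
\end{thm}

Together with \eqref{eq:capvol}, these theorems give:

\begin{cor}
Let $\al\ge1$, $L>0$, $0<R<R_0<\infty$ and $h(r)=\frac12|r|^2$. Let $\Psi$ range over the exact symplectic diffeomorphisms of $\A^n$ with $\NN{\Psi-\Phi^h}_{\al,L,R_0}\le\eps$. Let $s(\eps)$ be either the supremum of the measures of their measurable wandering sets in $\A^n_R$, or the supremum of the capacities of their wandering domains in $\A^n_R$. There are $c,C>0$ such that, for all small $\eps$,
\[ \exp\Big(-C\eps^{-\frac1{2(n-1)\al}}\Big)\le s(\eps)\le\exp\Big(-c\,\eps^{-\frac1{2(n-1)\al}}\Big). \]
\end{cor}

\subsection{The return map of the examples---Theorem~\ref{thD}}

Let $h(r)=\frac12|r|^2$. Our basic maps have the form
\begin{equation}\label{eq:Psi}
\Psi=\Phi^{W(\theta)}\circ\Psi_0,\qquad \Psi_0=\Phi^{h+N^{-2}V(\theta_n)},\qquad V(x)=-\frac{\cos^4\pi x}{2\pi^2}.
\end{equation}
They commute with the shift $\cS\colon r_1\mapsto r_1+1$. On $\R^{2n}=(\R^2)^n$, with points $\zeta=(x_i,y_i)_{1\le i\le n}$, we set
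\[ I_i=\tfrac12(x_i^2+y_i^2),\qquad \cH=\tfrac12(I_1^2+\dots+I_n^2). \]

\begin{thm}[An almost integrable return map]\label{thD}
Let $\al\ge1$, $L>0$, and let $A\ge80$ be an integer. There is $C>0$ such that, for every large integer $p$ and for $N=p^{n-1}$, one can find
\begin{itemize}
\item[--] an integer $q$ with $\exp(p^{1/\al})\le q\le\exp(Cp^{1/\al})$,
\item[--] a real trigonometric polynomial $W$ on $\T^n$ with $\|W\|_{\al,L}\le N^{-2}$,
\item[--] points $\xi_s\in\A^n$, $s\ge0$, with $\xi_0\in\A^n_{2/p}$ and $\xi_{s+q^2}=\cS\xi_s$,
\item[--] a real-analytic symplectic chart $\kappa\colon(\R^{2n},0)\to(\A^n,\xi_0)$,
\end{itemize}
with the following properties, in which $\delta=q^{-40}$, $\eta=q^{-A}$ and $\kappa_\delta(\zeta)=\kappa(\delta\zeta)$.
\begin{itemize}
\item[(i)] For $s\ge0$ and $k\in\Z$, $\dist(\xi_s,\cS^k\xi_0)\ge1/q$ unless $s=kq^2$.
\item[(ii)] The maps $\kappa$ and $\kappa^{-1}$ are holomorphic, with derivatives bounded by $q^3$, on the complex balls of radius $q^{-6}$ about $0$ and $\xi_0$.
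\item[(iii)] Let $\Psi$ be given by \eqref{eq:Psi}, and let $\zeta\in\C^{2n}$, $|\zeta|\le10$. Then $\Psi^s(\kappa_\delta(\zeta))$ lies within $q^{-19}$ of $\xi_s$ for $0\le s\le q^2$, and the return map $P=\kappa_\delta^{-1}\circ\cS^{-1}\circ\Psi^{q^2}\circ\kappa_\delta$ satisfies
\[ |P(\zeta)-\Phi^{\eta\cH}(\zeta)|\le\eta^2. \]
\end{itemize}
\end{thm}

It is essential that $A$ can be taken large while the exponent in $\delta$ stays fixed.

\subsection{Further comments}

Theorem~\ref{thA} concerns a fixed confinement radius, which is all that wandering sets require. The estimate of \cite{ZZ} has a smaller time exponent, but its radius tends to $0$ with $\eps$. The version of Theorem~\ref{thA} for autonomous quasi-convex flows is Corollary~\ref{cor:aut}.

As in \cite{LMS}, the examples are built for $h=\frac12|r|^2$ only. In Theorem~\ref{thC}(iii), the analytic norm is controlled on an arbitrary bounded range of actions, exactly as in the hypothesis of Theorem~\ref{thB}. We do not know whether an \emph{open} wandering set can be obtained with $\al=1$ and $R_0=\infty$.

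\section{Stability theory at the optimal exponent}\label{s2}

\subsection{Reduction to flows---Theorem A$'$}

\begin{thmAp}
Let $\al,L,R,R_0,\rho,h$ be as in Theorem~\ref{thA}. There exist $\eps_*,c_*>0$ such that, if $f\in G^{\al,L}(\A^n_{R_0}\times\T)$ has norm at most $\eps\le\eps_*$, then every solution of the Hamiltonian $h(r)+f(\theta,r,t)$ with $|r(0)|\le R$ satisfies $|r(t)-r(0)|\le\rho$ for $|t|\le\exp(c_*\eps^{-a})$. The constants depend on $h$ only through an upper bound for its norm and a lower bound for its Hessian.
\end{thmAp}

The passage to maps relies on the following result, due to Kuksin and P\"oschel \cite{KP} when $\al=1$.

\begin{thmq}[Suspension, {\cite[\S2.1]{LMS}}]
Let $\al\ge1$, $0<R_1<R_0$ and $h\in G^{\al,L}(\overline B_{R_0})$. There are $\eps_1,L_1,C>0$ such that every exact symplectic $\Psi$ with $\NN{\Psi-\Phi^h}_{\al,L,R_0}\le\eps\le\eps_1$ coincides on $\A^n_{R_1}$ with $\Phi^{h+f}$, where $f$ is $1$-periodic in time and $\|f\|_{\al,L_1,R_1}\le C\eps$.
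\end{thmq}

Taking $R+\rho<R_1<R_0$, we see that Theorem~A$'$ implies Theorem~\ref{thA}. Theorem~\ref{thB} follows, with smaller constants, because the sets $\Psi^k(\cW)$, $0\le k\le\exp(c_*\eps^{-a})$, are disjoint subsets of $\A^n_{R_0}$ of equal measure.

We shall work with the norms
\[ |f|_{U,\la}=\sum_{m\ge0}\frac{\la^m}{m!^\al}\sup_U\|D^mf\|, \]
whose properties (G0)--(G5) are proved in the appendix. For a function $f$ on $\T^n\times U\times\T$, with $U\subset\R^n$ open, $|f|_{U,\la,\nu}$ denotes the norm of width $\la$ of the rescaled function $(\theta,y,t)\mapsto f(\theta,\nu y,t)$. It is non-decreasing in $U$, $\la$ and $\nu$. We call $h$ \emph{$E$-convex for $(U,\la,\nu)$} if
\[ |D^2h|_{U,\la,\nu}\le E\qquad\text{and}\qquad D^2h\ge E^{-1}\ \text{ on } U, \]
the Hessian being taken with respect to $r$. Our convention for brackets is $\{F,\chi\}=dF(X_\chi)$.

\subsection{One-phase averaging and confinement}

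The next lemma is a Gevrey form of Neishtadt's theorem \cite{Nei}; compare \cite{MS02}. As in \cite{F}, we estimate vector fields rather than functions. We write $U^{-\sigma}$ for the set of points at distance greater than $\sigma$ from the complement of $U$. The time $\tau\in[0,1]$ is a parameter, and all bounds are uniform in~$\tau$.

\begin{lemma}\label{lem:nei}
There is $c=c(\al)>0$ with the following property. Let $U$ be open in $\A^n$ or $\R^{2n}$, and let $G=G_0(z)+G_1(z,\tau)$ satisfy
\[ |DG_0|_{U,\la}\le\eta_0,\qquad |DG_1|_{U,\la}\le\eta_1\le\eta_0\le c\la. \]
Then there are functions $\oG(z)$ and $F(z,\tau)$ on $U'=U^{-\la/2}$ such that $\Phi^G=\Phi^{\oG+F}$ on $U^{-\la}$ and
\[ |D(\oG-G_0)|_{U',\la/2}\le2\eta_1,\qquad |DF|_{U',\la/2}\le\eta_1\exp\big(-c(\la/\eta_0)^{1/\al}\big). \]
\end{lemma}

\begin{proof}
Let $m=\lfloor(c_0\la/\eta_0)^{1/\al}\rfloor$, where $c_0(\al)$ is small. We take $c\le c_0$, so that $m\ge1$. Put $\sigma=\la/(2m)$, $U_i=U^{-i\sigma}$ and $\la_i=\la-i\sigma$. For $i\le m$ we construct Hamiltonians $\oG_i(z)+F_i(z,\tau)$ with $|DF_i|_{U_i,\la_i}\le2^{-i}\eta_1$, starting from $\oG_0=G_0$ and $F_0=G_1$.

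Let $\langle F_i\rangle$ be the mean of $F_i$ in $\tau$. Set
\[ \oG_{i+1}=\oG_i+\langle F_i\rangle,\qquad \tilde F=F_i-\langle F_i\rangle,\qquad \chi_\tau=\int_0^\tau\tilde F(\cdot,\tau')\,d\tau' . \]
We change variables by $\Phi^{\chi_\tau}$, the flow being taken with $\tau$ frozen. This is the identity for $\tau=0$ and $\tau=1$. The new Hamiltonian is
\[ (\oG_{i+1}+\tilde F)\circ\Phi^{\chi_\tau}-\int_0^1\tilde F\circ\Phi^{s\chi_\tau}ds=\oG_{i+1}+F_{i+1},\qquad
F_{i+1}=\int_0^1\{\oG_{i+1}+s\tilde F,\chi_\tau\}\circ\Phi^{s\chi_\tau}ds. \]
On $(U_i,\la_i)$ we have $|D\chi_\tau|\le2^{1-i}\eta_1<\sigma/2$ and $|D(\oG_{i+1}+s\tilde F)|\le5\eta_0$. Since $m^\al\eta_0/\la\le c_0$, properties (G1) and (G2) give, on $(U_i,\la_i-\sigma/2)$,
\[ |D^2\chi_\tau|\le Cc_0,\qquad |D\{\oG_{i+1}+s\tilde F,\chi_\tau\}|\le Cc_0\,2^{-i}\eta_1, \]
with $C=C(\al)$. By (G4), $\Phi^{s\chi_\tau}$ maps $U_{i+1}$ into $U_i$ and $|D\Phi^{s\chi_\tau}|_{U_{i+1},\la_{i+1}}\le2$. The chain rule and (G3) give the required bound on $DF_{i+1}$ if $c_0$ is small.

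Take $\oG=\oG_m$ and $F=F_m$, and decrease $c$ so that $2^{-m}\le\exp(-c(\la/\eta_0)^{1/\al})$. All the vector fields involved are bounded by $4\eta_0<\la/2$. Hence solutions starting in $U^{-\la}$ stay in $U'$, and the time-one maps agree there.
\end{proof}

We deduce Lochak's confinement near a periodic frequency \cite{L}, in a scale-invariant form.

\begin{lemma}\label{lem:conf}
Given $E\ge1$, there are $C_1,c_1>0$, depending only on $n,\al,E$, with the following property. Let $0<\la\le1$, let $U$ be the open ball of radius $C_1\varrho$ about $r_*$, and let $h$ be $E$-convex for $(U,\la,\varrho)$. Assume that, for some integer $T\ge1$,
\[ |f|_{U,\la,\varrho}\le\la\varrho^2,\qquad \dist(T\nabla h(r_*),\Z^n)\le T\varrho\le c_1\la . \]
Then every solution of $h+f$ with $r(t_*)=r_*$ satisfies $r(t)\in U$ for $|t-t_*|\le\exp\big(c_1(\la/(T\varrho))^{1/\al}\big)$.
\end{lemma}

\begin{proof}
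Choose $\omega_*\in T^{-1}\Z^n$ with $|\nabla h(r_*)-\omega_*|\le\varrho$. Put $t=t_*+T\tau$, $\theta=\phi+T\tau\omega_*$ and $r=r_*+\varrho y$. The motion of $(\phi,y)$ is governed by $G_0+G_1$, where
\[ G_0=\frac T\varrho\big(h(r_*+\varrho y)-h(r_*)-\varrho\,\omega_*\cdot y\big),\qquad G_1=\frac T\varrho f, \]
and $G_1$ is $1$-periodic in $\tau$. By (G2), Lemma~\ref{lem:nei} applies on $\{|y|<C_1\}$ with width $\la/2$, with $\eta_1=C_0T\varrho$ and $\eta_0=C'T\varrho$, provided $c_1$ is small. Here $C_0$ depends only on $\al$, and $C'$ on $\al,E,C_1$.

Let $\phi_0$ be the initial angle. By convexity, the resulting function $\oG$ satisfies
\[ \frac{\oG(\phi,y)-\oG(\phi_0,0)}{T\varrho}\ge\frac{|y|^2}{2E}-|y|-2C_0(\sqrt n+|y|). \]
Fix $C_1>2$ so that the right-hand side is at least $1$ for $|y|\ge C_1-2$. Let $\Theta=\exp(c_1(\la/(T\varrho))^{1/\al})$. Consider one period in $\tau$ which starts with $|y|<C_1-2$. If $c_1$ is small, $y$ moves by at most $\eta_1\le1$ during this period. The values of $\oG$ at its two ends differ by at most $\sup|\{\oG,F\}|\le T\varrho/(3\Theta)$. By induction, $|y|<C_1-2$ at all integer times $0\le\tau\le2\Theta$. Negative times are treated in the same way.
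\end{proof}

\subsection{Non-resonant averaging along an arc}

We write $\Omega=(\nabla h,1)\in\R^{n+1}$. Resonances are indexed by vectors $l\in\Z^{n+1}$, with Euclidean norm $|l|$.

\begin{lemma}\label{lem:nonres}
Let $K$ be large enough in terms of $n,\al,E$, let $\nu>0$, and put
\[ K'=K^{5n},\qquad \nu'=\nu/K',\qquad w=K^2\nu' . \]
Let $\Gamma\subset\R^n$ be compact and let $U(\sigma)$ be its open $\sigma$-neighbourhood. Assume that, for $(U(\nu/K),K^{-1/2},\nu/K)$, the function $h$ is $E$-convex and $|f|\le\nu^2K^{-13n}$. Assume also that
\[ |l\cdot\Omega(r)|\ge w\qquad\text{for } r\in\Gamma,\ 0<|l|\le K. \]
Then there are functions $g(r)$ and $f'(\theta,r,t)$ such that, for $(U(2\nu'),K'^{-1/2},\nu')$,
\[ |f'|\le\nu^2K'^{-13n},\qquad |\nabla g|\le\nu'/K,\qquad |D^2g|\le1/K . \]
Moreover, to each solution of $h+f$ with $r(t)\in\Gamma$ there corresponds a solution of $h+g+f'$, on the same time interval, whose actions are within $\nu'/K$ of $r(t)$.
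\end{lemma}

\begin{proof}
We perform $J=65n^2$ steps. All norms are taken at the scale $\nu'$, and $C$ depends only on $n,\al,E$. Let $U_i=U((J+2-i)\nu')$ and $\la_i=8^{-i}K^{-1/2}$. By (G2), one derivative in the rescaled variables costs a factor $CK^{1/2}$ when the width is halved.

Let $0<|l|\le K$. Since $K\nu'=w/K$, we have $|l\cdot\Omega|>w/2$ on $U_0$, and the terms of positive order in the norm of $l\cdot\Omega$ add up to at most $EK\nu'\le w/4$. Applying (G3) to $x\mapsto1/x$ on $\{|x|>w/2\}$, we find that $1/(l\cdot\Omega)$ has norm at most $4/w$ on $(U_0,\la_0)$.

Suppose that after $i$ steps the Hamiltonian is $h+g_i(r)+f_i$, with
\[ |f_i|_{U_i,\la_i,\nu'}\le e_i:=\nu^2K^{-13n-i}=\nu'^2K^{-3n-i}, \]
and with $g_i$ of norm at most $e_0+\dots+e_{i-1}$. Split the Fourier series of $f_i$ in $(\theta,t)$ as $\langle f_i\rangle+f_<+f_>$, according to whether $l=0$, $0<|l|\le K$ or $|l|>K$. Set
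\[ g_{i+1}=g_i+\langle f_i\rangle,\qquad \chi=\sum_{0<|l|\le K}\frac{f_{i,l}(r)\,\ex^{2\pi \mathrm i\,l\cdot(\theta,t)}}{2\pi \mathrm i\,l\cdot\Omega(r)} . \]
The time-one map of $\chi$ in the extended phase space preserves $t$. It transforms the Hamiltonian into $h+g_{i+1}+f_{i+1}$, where
\[ f_{i+1}=f_>\circ\Phi^\chi+\int_0^1\{g_{i+1}+sf_<,\chi\}\circ\Phi^{s\chi}\,ds . \]

By (G5) with $k=2n+6$, the norm of $f_>$ at width $\la_i/2$ is at most $CK^{-2}e_i$. Hence that of $f_<$ is at most $3e_i$. By (G5) again, $|\chi|\le CK^{n+1}e_i/w$ at width $\la_i$. The vector field of $\chi$ in the rescaled variables therefore has norm at most $CK^ne_i/\nu'^2\le CK^{-2n}$ at width $\la_i/2$. At width $\la_i/4$, the bracket has norm at most
\[ CK^{1/2}e_0\cdot K^ne_i/\nu'^2\le CK^{-2}e_i . \]
By (G3) and (G4), $|f_{i+1}|_{U_{i+1},\la_{i+1},\nu'}\le CK^{-2}e_i\le e_{i+1}$.

Take $g=g_J$ and $f'=f_J$. We have $e_J\le\nu^2K'^{-13n}$ and $\la_J\ge4K'^{-1/2}$. The bounds on $g$ follow from $|g|\le2\nu'^2K^{-3n}$ and (G2). Each of the maps $\Phi^{-\chi}$ moves the actions by at most $CK^{-2n}\nu'$, which gives the last assertion.
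\end{proof}

\subsection{Proof of Theorem A$'$}

\subsubsection{Set-up}

Choose $E\ge2$ so that $h$ is $(E/2)$-convex for $(B_{R_0},L^\al/2,1)$. Let $K_0$ be a large constant, independent of $\eps$. Define
\[ K_{j+1}=K_j^{5n},\qquad \nu=(K_0^{13n}\eps)^{1/2},\qquad M=\nu^{-1/(n-1)},\qquad s_j=\sum_{i<j}K_i^{-1}\le2/K_0 . \]
We take $\eps$ small after $K_0$ has been fixed. Note that $M^{1/\al}$ is a constant multiple of $\eps^{-a}$.

Assume, for a contradiction, that a solution with $|r(0)|\le R$ first reaches $|r(t)-r(0)|=\rho$ at a time $t$, positive or negative, such that
\begin{equation}\label{eq:time}
|t|\le\exp\big(c_1(K_0^{-1/2}M/2)^{1/\al}\big).
\end{equation}
Let $\cI_0$ be the interval with ends $0$ and $t$.

We shall construct compact intervals $\cI_0\supset\cI_1\supset\cdots$, Hamiltonians $h_j+f_j$, and solutions $(\theta^j(t),r^j(t))$ of $h_j+f_j$ on $\cI_j$. For $j=0$ these are the given data. Let $U_j$ be the open $(\nu/K_j)$-neighbourhood of $r^j(\cI_j)$, and put $\omega^j(t)=\nabla h_j(r^j(t))$ and $\Omega^j=(\omega^j,1)$. We require:
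\begin{itemize}
\item[(a)] $U_j\subset B_{R_0}$, and for $(U_j,K_j^{-1/2},\nu/K_j)$ one has $|D^2(h_j-h)|\le s_j$ and $|f_j|\le\nu^2K_j^{-13n}$;
\item[(b)] $|\omega^j-\omega^0|\le s_j\nu$ on $\cI_j$;
\item[(c)] $\diam r^j(\cI_j)\ge\nu/K_j$;
\item[(d)] there are two linearly independent integer vectors $l$, with $|l|\le K_j$, for each of which $l\cdot\Omega^j$ vanishes somewhere on $\cI_j$.
\end{itemize}
By (a), $h_j$ is $E$-convex and $|\dot r^j|\le\nu^2K_j^{1/2-13n}$. Then (c) forces the length of $\cI_j$ to be at least $K_j^{13n-2}/\nu$. This tends to infinity, so the construction will give the desired contradiction.

For $j=0$, properties (a)--(c) are clear from (G0). By convexity, some component $\omega^0_i$ sweeps an interval of length at least $\rho/(E\sqrt n)$. This interval contains two distinct fractions with denominator $\lceil2E\sqrt n/\rho\rceil$, which gives (d) if $K_0$ is large.

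Now suppose that stage $j$ has been constructed. Write $K=K_j$, $\nu'=\nu/K_{j+1}$ and $w=K^2\nu'=\nu K^{2-5n}$.

\subsubsection{First step: the arc meets no double resonance}

\begin{lemma}\label{lem:double}
There are no $t_*\in\cI_j$ and linearly independent $l,l'\in\Z^{n+1}$ with $|l|,|l'|\le K$ such that $|l\cdot\Omega^j(t_*)|\le5w$ and $|l'\cdot\Omega^j(t_*)|\le5w$.
\end{lemma}

\begin{proof}
Suppose the contrary. Let $\omega=\omega^j(t_*)$, and let $k,k'\in\Z^n$ consist of the first $n$ components of $l,l'$. We have $k\ne0$, since $5w<1$. If $k$ and $k'$ were dependent, then for $k_i\neq0$ the vector $k_il'-k_i'l$ would be a non-zero integer multiple of $(0,\dots,0,1)$. This would give $1\le10Kw$, which is false. So, after renumbering, $\Delta=k_1k_2'-k_2k_1'$ satisfies $1\le|\Delta|\le K^2$. By Cramer's rule, $\Delta\omega_1$ and $\Delta\omega_2$ are within $10Kw$ of integer combinations of $1,\omega_3,\dots,\omega_n$ with coefficients bounded by $K^2$.

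Let $Q=K^5M$. Dirichlet's theorem gives an integer $1\le T_0\le Q^{n-2}$ with $\dist(T_0\omega_i,\Z)\le1/Q$ for $3\le i\le n$; if $n=2$, take $T_0=1$. Then $T=|\Delta|T_0$ satisfies
\begin{equation}\label{eq:dir}
T\le K^{5n-8}M^{n-2},\qquad \dist(T\omega,\Z^n)\le C(n)\Big(\frac{K^2}Q+KwQ^{n-2}\Big)\le\frac1{K^2M}.
\end{equation}

\emph{Case 1: $T\le M^{n-2}$.} We use the original Hamiltonian. Let $\varrho=2/(TM)$, so that $2\nu\le\varrho\le2/M$. By (b) and \eqref{eq:dir},
\[ \dist(T\omega^0(t_*),\Z^n)\le1/M+T\nu\le T\varrho . \]
Also $\eps\le K_0^{-1/2}\varrho^2$. For small $\eps$, Lemma~\ref{lem:conf} therefore applies to $h+f$ with $\la=K_0^{-1/2}$. By \eqref{eq:time}, $r^0(\cI_0)$ lies in a ball of radius $2C_1/M<\rho/2$. This contradicts the definition of $\cI_0$.

\emph{Case 2: $T>M^{n-2}$.} We use the averaged Hamiltonian. Let $\varrho=1/(K^2TM)$. By \eqref{eq:dir},
\[ \nu K^{6-5n}\le\varrho\le\nu K^{-2}. \]
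The upper bound gives $C_1\varrho<\nu/(2K)$, so the ball of radius $C_1\varrho$ about $r^j(t_*)$ lies in $U_j$. The lower bound gives $\nu^2K^{-13n}\le K^{-1/2}\varrho^2$. Hence Lemma~\ref{lem:conf} applies to $h_j+f_j$ with $\la=K^{-1/2}$. Since $\la/(T\varrho)=K^{3/2}M$, the confinement time exceeds \eqref{eq:time}. Thus $\diam r^j(\cI_j)<\nu/K$, which contradicts (c).
\end{proof}

\subsubsection{Second step: passing to the next scale}

For each primitive $l$ with $|l|\le K$, taken up to sign, let
\[ Z_l=\{t\in\cI_j:\ |l\cdot\Omega^j(t)|\le w\}. \]
These finitely many compact sets are pairwise disjoint by Lemma~\ref{lem:double}, and at least two of them are non-empty by (d). Choose $t_1\in Z_{l_1}$ and $t_2\in Z_{l_2}$, with $l_1\neq\pm l_2$, so that $|t_2-t_1|$ is minimal. Let $\cI_{j+1}$ be the interval with ends $t_1$ and $t_2$.

By minimality, the interior of $\cI_{j+1}$ meets no $Z_l$. Hence $|l\cdot\Omega^j|\ge w$ on $\cI_{j+1}$ for all $0<|l|\le K$. Apply Lemma~\ref{lem:nonres} to $h_j+f_j$ with $\Gamma=r^j(\cI_{j+1})$. It yields $h_{j+1}=h_j+g$, $f_{j+1}=f'$ and a solution on $\cI_{j+1}$ such that
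\begin{equation}\label{eq:move}
|r^{j+1}-r^j|\le\nu'/K,\qquad |\omega^{j+1}-\omega^j|\le(E+1)\nu'/K\le\nu' .
\end{equation}
Properties (a) and (b) follow at stage $j+1$.

Choose the signs of $l_1$ and $l_2$ so that $x=l_1\cdot\Omega^j$ and $y=l_2\cdot\Omega^j$ are positive on $\cI_{j+1}$. By Lemma~\ref{lem:double},
\[ x(t_1)=w,\quad y(t_1)>5w,\qquad x(t_2)>5w,\quad y(t_2)=w . \]
So $x-y$ and $x-2y$ are both less than $-3w$ at $t_1$, and both greater than $3w$ at $t_2$. By \eqref{eq:move}, replacing $\Omega^j$ by $\Omega^{j+1}$ changes them by at most $3K\nu'<w$. Thus (d) holds at stage $j+1$, with the vectors $l_1-l_2$ and $l_1-2l_2$.

Finally, suppose that $|r^j(t_2)-r^j(t_1)|<2\nu'$. The segment joining these points would lie in $U_j$, and we would get $4K^2\nu'<x(t_2)-x(t_1)\le2EK\nu'$, which is false. Together with \eqref{eq:move}, this gives (c) at stage $j+1$. The induction is complete and Theorem~A$'$ is proved. \qed

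\subsection{Autonomous quasi-convex flows}

The following consequence is not used below. We record it for comparison with \cite{BM,ZZ}.

\begin{cor}\label{cor:aut}
The conclusion of Theorem~A$'$ holds for autonomous Hamiltonians $h(r)+f(\theta,r)$ in $G^{\al,L}(\A^{n+1}_{R_0})$ with $\|f\|_{\al,L,R_0}\le\eps\le\eps_*$, if $\nabla h$ does not vanish and $D^2h$ is positive definite on $(\nabla h)^\perp$.
\end{cor}

\begin{proof}
By compactness we may work near a given action, with $\rho$ small. After a signed permutation of the coordinates, $\partial_{r_{n+1}}h>0$ there. By the implicit function theorem, which holds in Gevrey classes \cite{Ko}, the nearby levels $\{h=e\}$ are graphs $r_{n+1}=-h_e(r_1,\dots,r_n)$. The functions $h_e$ are Gevrey and strictly convex, uniformly in $e$.

The flow, for $0\le s\le1$, of the vector field $-f\,\big(\partial_{r_{n+1}}(h+sf)\big)^{-1}\partial_{r_{n+1}}$ carries $\{h=e\}$ to $\{h+f=e\}$. By (G0)--(G4), the latter is a graph $r_{n+1}=-h_e-f_e$, where $f_e=O(\eps)$ in a fixed Gevrey norm. With $\theta_{n+1}$ as time, the motion on this level is governed by $h_e+f_e$. Since $\dot\theta_{n+1}$ is bounded, Theorem~A$'$ gives the result.
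\end{proof}

\section{Trigonometric synchronization---proof of Theorem~\ref{thD}}\label{s3}

Fix $m=2A+63$ and $\gamma=2\pi/(m+2)$. The integer $p$ is large. Until it is specified in Section~\ref{s33}, $q$ is any multiple of $(m+2)N$ with $q\ge\exp(p^{1/\al})$. In particular $q$ dominates every fixed power of $N$. Constants, and the radii of balls called \emph{fixed}, do not depend on $p$ or $q$.

\subsection{The pendulum and the reference points}

Consider the pendulum $\frac12v^2+V(\theta)$. The last factor of $\Psi_0$ is its time-$1/N$ map, with $v=Nr_n$. Its upper separatrix is $\vartheta_0(\tau)=\frac1\pi\arctan\tau$. The rotation of energy $E>0$ has period
\[ \cT(E)=\int_0^1\big(2(E-V(\theta))\big)^{-1/2}d\theta . \]
Since the only zero of $V$ has order four, $\cT(E)\asymp E^{-1/4}$ and $-\cT'(E)\asymp E^{-5/4}$ as $E\to0$. From now on $E$ is defined by $\cT(E)=q/N$, and $M=-\cT'(E)$. Thus
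\[ E\asymp(N/q)^4,\qquad M\asymp(q/N)^5 . \]
The integral formula shows that $\cT$ is holomorphic on the disc of radius $E/2$ about $E$, with $|\cT'|\le3M$ there.

Let $\vartheta(\tau)$ be the increasing solution of energy $E$ with $\vartheta(0)=0$. It is odd, $\vartheta(q/(2N))=\frac12$, and $\vartheta\ge\vartheta_0$ for $\tau\ge0$. On a fixed complex disc about $0$ it is holomorphic, with $\vartheta'$ close to $1/\pi$.

For $s=jq+s'$ with $0\le s'<q$, we define the components $(\theta_i,r_i)$ of $\xi_s$ to be
\[ \Big(\frac{s'j}q,\frac jq\Big)\ \ (i=1),\qquad \Big(\frac s{p^{i-1}},\frac1{p^{i-1}}\Big)\ \ (1<i<n),\qquad \Big(\vartheta\Big(\frac sN\Big),\frac1N\vartheta'\Big(\frac sN\Big)\Big)\ \ (i=n). \]
Clearly $\xi_0\in\A^n_{2/p}$ and $\xi_{s+q^2}=\cS\xi_s$. All the angles of $\xi_s$ vanish when $q\mid s$. We have $\xi_{s+1}=\Psi_0(\xi_s)$, except that $r_1$ jumps by $1/q$ when $q\mid s+1$.

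If $q\nmid s$, the last angle of $\xi_s$ is at distance at least $\vartheta_0(1/N)\ge1/q$ from $0$. If $s=jq$, the first action is $j/q$. This proves part~(i) of Theorem~\ref{thD}.

We introduce coordinates $(X,Y)$ in each factor, centred at $\xi_0$, by
\[ \iota_i(X,Y)=\Big(X,\ r_i(\xi_0)+\frac Yq\Big)\quad(i<n),\qquad
\iota_n(X,Y)=\Big(\vartheta(X),\ \frac1N\Big(\vartheta'(X)+\frac Y{M\vartheta'(X)}\Big)\Big). \]
Then $\iota_i^*(d\theta_i\wedge dr_i)=dX\wedge dY/M_i$, where $M_i=q$ for $i<n$ and $M_n=NM$. Note that $q\le M_i\le q^5$.

\begin{lemma}\label{lem:shear}
In these coordinates, each factor of $\Psi_0^q$ is an area-preserving germ $S_i$ with $S_i(X,Y)=(X+Y,Y)+O(X^2+Y^2)$. It extends holomorphically to a fixed ball, with a uniform bound.
\end{lemma}

\begin{proof}
For $i<n$, $S_i$ is exactly the linear shear. For $i=n$, the energy of the pendulum is $E+\cE/M$, where
\[ \cE(X,Y)=Y+\frac{Y^2}{2M\vartheta'(X)^2}. \]
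The pendulum flow is the Hamiltonian flow of $\cE$ for $dX\wedge dY$. Subtracting one full turn, we see that $S_n(X,Y)$ is obtained by following this flow for the time
\[ t(X,Y)=\cT(E)-\cT(E+\cE/M). \]
The function $\cE$ is holomorphic and bounded by $1$ on a fixed ball. Since $1/M\le E/2$, the function $t$ is holomorphic there, with $|t|\le3|\cE|$ and $t=Y+O(X^2+Y^2)$. The vector field of $\cE$ equals $(1,0)$ at the origin. The lemma follows on a smaller fixed ball.
\end{proof}

\subsection{The ideal kick}

\begin{lemma}\label{lem:birk}
Let $S$ be one of the germs $S_i$ and let $0\le\beta\le1$. There are a real even polynomial $u(X)$ of degree at most $m+1$ and a real-analytic area-preserving germ $\sigma$ fixing $0$ such that
\[ \sigma^{-1}\circ\Phi^u\circ S\circ\sigma(z)=\Phi^{\gamma I+\beta I^2/2}(z)+O(|z|^{m+1}),\qquad I=\tfrac12(z_1^2+z_2^2). \]
The coefficients of $u$ are uniformly bounded. The maps $\sigma^{\pm1}$ are holomorphic and uniformly bounded on a fixed ball.
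\end{lemma}

\begin{proof}
Write $u=\sum_{j=1}^ku_jX^{2j}$, where $2k=m+1$, and take $u_1=1-\cos\gamma$. The linear part of $\Phi^u\circ S$ is
$\left(\begin{smallmatrix}1&1\\-2u_1&1-2u_1\end{smallmatrix}\right)$.
Its trace is $2\cos\gamma$ and its upper right entry is positive, so it is conjugate in $SL_2(\R)$ to the rotation $\Phi^{\gamma I}$.

We have $\ex^{\mathrm ij\gamma}\ne1$ for $1\le j\le m+1$. Birkhoff's procedure therefore gives the normal form $\Phi^{\gamma I+b_2I^2+\dots+b_kI^k}+O(|z|^{m+1})$. The conjugacy is a fixed linear map composed with the time-one maps of homogeneous polynomials of degrees $3,\dots,m+1$. The coefficients of these polynomials, and the $b_j$, are fixed polynomial functions of the $u_j$ and of the $m$-jet of $S$.

Adding $cX^{2j}$ to $u$, with $j\ge2$, composes the map with $\Phi^{cX^{2j}}$. In the normalizing coordinates, $X^{2j}=\ell(z)^{2j}+O(|z|^{2j+1})$ for a fixed non-zero linear form $\ell$. Hence $b_2,\dots,b_{j-1}$ do not change, while $b_j$ increases by $c$ times the mean of $\ell^{2j}$ on $\{I=1\}$. This mean is a positive constant. We can thus choose $u_2,\dots,u_k$ in turn so that $b_2=\beta/2$ and $b_3=\dots=b_k=0$. All the bounds are uniform by Lemma~\ref{lem:shear}.
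\end{proof}

Apply the lemma to $S_i$ with $\beta=q^{79-A}/M_i$, and call the results $u^{(i)}$ and $\sigma_i$. Define
\[ \kappa(z)=\Big(\iota_i\circ\sigma_i\big(M_i^{1/2}z_i\big)\Big)_{1\le i\le n},\qquad z=(z_1,\dots,z_n)\in(\R^2)^n . \]
This chart is symplectic. On the balls in part~(ii) of Theorem~\ref{thD}, the coordinates $(X,Y)$ are $O(1/q)$, and the derivatives of $\kappa^{\pm1}$ are $O(\max M_i^{1/2})=O(q^{5/2})$. This proves part~(ii).

The \emph{ideal kick} is the function $W_0=U_0/q$, defined near $\theta=0$ by
\[ U_0(\theta)=-\theta_1+\sum_{i<n}u^{(i)}(\theta_i)+\frac q{M_n}\,u^{(n)}\big(\vartheta^{-1}(\theta_n)\big). \]
The function $U_0$ is holomorphic and uniformly bounded on a fixed ball. Define the \emph{ideal maps}, near $\xi_s$, by
\[ \Psi_s^\circ=\Phi^{W_0}\circ\Psi_0\ \text{ if } q\mid s+1,\qquad \Psi_s^\circ=\Psi_0\ \text{ otherwise}. \]
The term $-\theta_1$ produces the jump of $r_1$, so $\Psi_s^\circ(\xi_s)=\xi_{s+1}$. The other terms act as $\Phi^{u^{(i)}}$ in the coordinates $(X,Y)$.

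The centred maps $x\mapsto\Psi_s^\circ(\xi_s+x)-\xi_{s+1}$ depend only on $s$ modulo $q$. In the chart $\kappa$, their composition over one period rotates the $i$th plane by the angle $\gamma+q^{79-A}I_i(z)$, up to $O(|z|^{m+1})$. Now $q\gamma\in2\pi\Z$ and $q\cdot q^{79-A}\delta^2=\eta$. Therefore, as germs at the origin,
\begin{equation}\label{eq:ideal}
P^\circ:=\kappa_\delta^{-1}\circ\cS^{-1}\circ\Psi^\circ_{q^2-1}\circ\dots\circ\Psi^\circ_0\circ\kappa_\delta=\Phi^{\eta\cH}+O(|\zeta|^{m+1}).
\end{equation}

\subsection{The synchronizing polynomial and the choice of $q$}\label{s33}

\begin{lemma}\label{lem:psi}
Let $b\ge6$ be an integer and let $J=bp$. The trigonometric polynomial
\[ \psi(x)=\prod_{j=1}^J\Big(\cos^2\pi x-\frac{p^2}{j^2}\sin^2\pi x\Big) \]
has degree at most $J$, and satisfies $\psi(0)=1$ and $|\psi|\le1$ on $\T$. It vanishes at $\vartheta_0(k/p)$ for $0<|k|\le J$. Moreover $|\psi(x)|\le(2\ex/b)^{2J}$ for $\vartheta_0(b)\le|x|\le\frac12$.
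\end{lemma}

\begin{proof}
Put $t=|\tan\pi x|$ and $y=pt$. Then $\psi=(1+t^2)^{-J}\prod_{j\le J}(1-y^2/j^2)$, which gives the zeros.

If $y\le J/2$, Euler's product for $\sin(\pi y)/(\pi y)$ gives
\[ \prod_{j\le J}\Big|1-\frac{y^2}{j^2}\Big|\le\prod_{j>J}\Big(1-\frac{y^2}{j^2}\Big)^{-1}\le\ex^{2y^2/J}\le\Big(1+\frac{4y^2}{J^2}\Big)^J\le(1+t^2)^J , \]
so $|\psi|\le1$. If $y\ge J/2$, that is $t\ge b/2$, then $|1-y^2/j^2|\le4y^2/j^2$ for $j\le J$. Hence $|\psi|\le(2p)^{2J}/J!^2\le(2\ex/b)^{2J}\le1$. This extends to $x=\frac12$ by continuity.
\end{proof}

Substitute $\theta_i=\frac1{2\pi}\arcsin(\sin2\pi\theta_i)$ in $U_0$, and truncate the resulting power series in the sines. This gives a real trigonometric polynomial $U$, of degree at most $m+1$ and with uniformly bounded coefficients, such that $U-U_0=O(|\theta|^{m+2})$. Set
\[ g(\theta)=\psi(\theta_n)\prod_{1<i<n}\Big(\frac{\sin\pi p\theta_i}{p\sin\pi\theta_i}\Big)^2,\qquad \Pi(x)=1-(1-x^{m+2})^{m+2},\qquad W=\frac1q\,U\cdot\Pi(g). \]
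Then $g(0)=1$, $|g|\le1$, and $g$ has degree at most $J$ in each variable. The polynomial $\Pi$ vanishes to order $m+2$ at $0$, and $\Pi-1$ vanishes to order $m+2$ at $1$.

By Bernstein's inequality, a trigonometric polynomial $Q$ of degree at most $k$ in each variable satisfies
\[ \|Q\|_{\al,L}\le\|Q\|_{C^0}\Big(\sum_{j\ge0}\frac{(2\pi kL^\al)^j}{j!^\al}\Big)^n\le\|Q\|_{C^0}\exp\big(n\al L(2\pi k)^{1/\al}\big). \]
Hence $\|U\cdot\Pi(g)\|_{\al,L}\le\exp(C_2J^{1/\al})$, where $C_2\ge1$ depends only on $n,\al,L,m$. In particular, $C_2$ does not depend on $b$.

We now fix $b=\lceil2\ex^{C_2+1}\rceil$, and we let $q$ be the least multiple of $(m+2)N$ which exceeds $N^2\exp(C_2J^{1/\al})$. Then $\|W\|_{\al,L}\le N^{-2}$ and, for large $p$,
\begin{equation}\label{eq:q}
\exp(p^{1/\al})\le q\le\exp(2C_2J^{1/\al})\le(b/(2\ex))^{2J}.
\end{equation}

\begin{lemma}\label{lem:sync}
For every $s\ge0$, one has $|\Psi-\Psi_s^\circ|\le q^{-m}$ on the complex ball of radius $q^{-3}$ about $\xi_s$.
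\end{lemma}

\begin{proof}
We first show that $|g(\xi_s)|\le1/q$ when $q\nmid s$. If $p^{n-2}\nmid s$, there is $1<i<n$ such that $p^{i-2}\mid s$ and $p^{i-1}\nmid s$. The factor of $g$ with index $i$ then vanishes.

Otherwise, the last angle of $\xi_s$ is $\vartheta(k/p)$ for an integer $k$ with $0<|k|/p\le q/(2N)$. If $|k|>J$, then $\vartheta_0(b)\le|\vartheta(k/p)|\le\frac12$, and we conclude by Lemma~\ref{lem:psi} and \eqref{eq:q}. If $|k|\le J$, smooth dependence on the initial velocity over the time interval $[-b,b]$ gives $|\vartheta(k/p)-\vartheta_0(k/p)|\le CE$. Hence $|\psi(\vartheta(k/p))|\le2\pi JCE\le1/q$.

The gradient of $g$ is $O(J)$ on the complex strip of width $1/J$. So, on the complex ball of radius $q^{-2}$ about the angles of $\xi_s$, we have $|g|\le2/q$ if $q\nmid s$, and $|g-1|\le1/q$ if $q\mid s$. On this ball, $|W|\le Cq^{-m-3}$ in the first case and $|W-W_0|\le Cq^{-m-3}$ in the second. By Cauchy's inequalities, the corresponding gradients are at most $q^{-m}$ on the ball of half that radius. The lemma follows by applying this at $\xi_{s+1}$, since $\Psi_0$ is uniformly Lipschitz near $\xi_s$.
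\end{proof}

\subsection{Conclusion of the proof}

Write $\Psi_s^\circ(\xi_s+x)=\xi_{s+1}+L_sx+R_s(x)$, where $L_s$ is linear, $R_s(0)=0$ and $\|DR_s(x)\|\le C|x|$ on a fixed complex ball. We claim that
\begin{equation}\label{eq:cocycle}
\|L_{s'-1}\cdots L_s\|\le q^{16}\qquad\text{for all } 0\le s\le s'.
\end{equation}
The variational equation of the pendulum along $\vartheta$ has the solutions $\vartheta'$ and $\vartheta'\int_0^\tau\vartheta'^{-2}$. Their fundamental matrix at $\tau=0$ is diagonal, with entries close to $1/\pi$ and $\pi$. We have $\sqrt{2E}\le\vartheta'\le1$, $|\vartheta''|\le1$ and $\int_0^{q/N}\vartheta'^{-2}=M$. So these solutions and their derivatives are $O(M)$ on $[0,q/N]$.

For $0\le s<q$, it follows that $L_{s-1}\cdots L_0=D\Psi_0^s(\xi_0)$ has norm at most $CNM\le q^5$. Its inverse has the same norm, because it is symplectic. The product over a full period is conjugate to a rotation by $D\kappa(0)$, so its powers have norm at most $q^6$. These three bounds give \eqref{eq:cocycle}.

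Let $x_0=y_0$ be complex with $|x_0|\le q^{-36}$. Let $\xi_s+x_s$ and $\xi_s+y_s$ be the orbits of $\xi_0+x_0$ under the ideal maps and under $\Psi$ respectively. Suppose that $|x_k|,|y_k|\le q^{-19}$ for $k<s$, where $s\le q^2$. Variation of constants, \eqref{eq:cocycle} and Lemma~\ref{lem:sync} give
\[ |x_s|,\,|y_s|\le q^{-20}+q^{18}(Cq^{-38}+q^{-m})\le q^{-19},\qquad
|x_s-y_s|\le\frac Cq\max_{k<s}|x_k-y_k|+q^{18-m}. \]
By induction, for all $s\le q^2$,
\[ |x_s|,\,|y_s|\le q^{-19},\qquad |x_s-y_s|\le2q^{18-m}. \]

By part~(ii), this applies to the points $\kappa_\delta(\zeta)$ with $|\zeta|\le q$. On that ball, $P$ and $P^\circ$ are therefore holomorphic, with $|P^\circ|\le q^{24}$ and $|P-P^\circ|\le2q^{61-m}$. Also $|\Phi^{\eta\cH}|\le2q$ there. By \eqref{eq:ideal} and the Schwarz lemma, for $|\zeta|\le10$,
\[ |P-\Phi^{\eta\cH}|\le2q^{61-m}+2q^{24}(10/q)^{m+1}\le q^{62-m}\le\eta^2 . \]
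This proves Theorem~\ref{thD}. \qed

\section{Wandering sets and wandering balls---proof of Theorem~\ref{thC}}\label{s4}

\subsection{Overview and choice of the parameters}

Let $\la_*=1+(2nL)^\al$. Take $A=80$ if $\al=1$, and an integer $A>\max\{80,88/(\al-1)\}$ if $\al>1$. Apply Theorem~\ref{thD} with $L$ replaced by $(16\la_*)^{1/\al}$, and let $\Psi$ be the map \eqref{eq:Psi}. Our examples have the form
\[ \widetilde\Psi=\Psi\circ\Phi^{\widehat F}. \]
Here $\widehat F(\theta,r,\tau)$ is a Hamiltonian with bounded gradient such that, for all $\tau\in[0,1]$,
\begin{equation}\label{eq:small}
|D\widehat F|_{\{|r|<R_1+2\},\,4\la_*}\le N^{-2},
\end{equation}
where $R_1=\infty$ in parts (i) and (ii), and $R_1=R_0$ in part (iii). We can write
\[ \widetilde\Psi=\Phi^h\circ\Phi^{W(\theta+r)}\circ\Phi^{N^{-2}V(\theta_n+\tau r_n)}\circ\Phi^{\widehat F}. \]
By (G0), (G2) and (G3), the vector fields of the last three factors are $O(N^{-2})$ at width $4\la_*$. Since $\Phi^h$ is linear, (G4), (G3) and (G0) give
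\[ \NN{\widetilde\Psi-\Phi^h}_{\al,L,R_1}\le C_3N^{-2}, \]
with $C_3$ independent of $p$.

Given a small $\eps$, let $p$ be the least integer with $C_3p^{-2(n-1)}\le\eps$. Then $p^{1/\al}\le C\eps^{-a}$, and so
\begin{equation}\label{eq:delta}
\delta=q^{-40}\ge\exp(-C\eps^{-a}).
\end{equation}

From now on, $B_\varrho$ is the open ball of radius $\varrho$ in $\R^{2n}$. For small $\eps$ we have $\kappa_\delta(B_{10})\subset\A^n_R$. By Theorem~\ref{thD}(i), a set $\cW$ is wandering as soon as
\begin{equation}\label{eq:crit}
\widetilde\Psi^s(\cW)\ \text{ lies within } q^{-2} \text{ of } \xi_s \text{ for every } s\ge0 .
\end{equation}

\subsection{Compact wandering sets: part (ii)}

We use the classical KAM theorem for maps in the following special case (see \cite{Sh}, or \cite{P82} together with \cite{KP}).

\begin{thmq}[KAM]
Let $Q\subset\R^n$ be a closed cube and let $\mathcal N$ be a complex neighbourhood of $(\R/2\pi\Z)^n\times Q$. Every real-analytic exact symplectic map which is close enough to $(\varphi,I)\mapsto(\varphi+I,I)$ on $\mathcal N$ has a compact invariant subset of $(\R/2\pi\Z)^n\times Q$ of relative measure at least $1/2$.
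\end{thmq}

Take $\widehat F=0$. For $0\le t\le1$, the map $\Phi^{t\cH}$ sends the complex unit ball into the ball of radius $2$. The map $\Phi^{\eta\cH}$ is $(1+C\eta)$-Lipschitz on the ball of radius $3$. By Theorem~\ref{thD}(iii) and induction,
\[ |P^k-\Phi^{k\eta\cH}|\le k(1+C\eta)^k\eta^2\le C'\eta\qquad\text{on the complex unit ball, for } 0\le k\le1/\eta . \]
Note that $1/\eta$ is an integer.

Use symplectic polar coordinates $(\varphi,I)$ over $Q=[\frac1{8n},\frac1{4n}]^n$. In these coordinates $\Phi^\cH$ is the map $(\varphi,I)\mapsto(\varphi+I,I)$. The map $P^{1/\eta}$ is exact, because it is symplectic on a ball to which the form $\sum I_i\,d\varphi_i$ extends smoothly. For large $p$, it therefore has a compact invariant set $\mathcal K\subset B_1$ of measure at least $c(n)>0$.

All the forward iterates of $\mathcal K$ under $P$ lie in $B_3$. Since $\Psi$ commutes with $\cS$, Theorem~\ref{thD}(iii) shows that $\cW=\kappa_\delta(\mathcal K)$ satisfies \eqref{eq:crit}. Its measure is at least $c(n)\delta^{2n}$, and we conclude by \eqref{eq:delta}. \qed

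\subsection{Making the return map autonomous}

We embed $P$ in a flow up to an exponentially small error. This is a known property of analytic maps close to the identity \cite{Nei,BG,GV}. We derive the form we need from Lemma~\ref{lem:nei}.

The map $\Phi^{-\eta\cH}\circ P\colon(x,y)\mapsto(x',y')$ is real, symplectic, and $O(\eta^2)$-close to the identity on the complex ball of radius $10$. It therefore has a generating function $\Sigma(x,y')$, holomorphic and $O(\eta^2)$ on the ball of radius $9$:
\[ x'=x+\partial_{y'}\Sigma,\qquad y=y'+\partial_x\Sigma . \]
The maps generated by $\tau\Sigma$, $0\le\tau\le1$, form the flow of the Hamiltonian $(x',y')\mapsto\Sigma(x,y')$, where $x$ is expressed in terms of $(x',y',\tau)$; this isotopy is also used in \cite[\S2.2]{LMS}. Composing with $\Phi^{\tau\eta\cH}$, we get $P=\Phi^{\eta\cH+G_1}$, where $G_1(\zeta,\tau)$ is holomorphic and $O(\eta^2)$ for $|\zeta|\le7$.

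Apply Lemma~\ref{lem:nei} on $B_6$, with Gevrey exponent $1$ and a small fixed width. We obtain $\oG$ and $F$ on $B_5$, which we normalize to vanish at $\zeta=0$. In a fixed analytic norm,
\begin{equation}\label{eq:aut}
\eta^{-1}\oG=\cH+O(\eta),\qquad F=O(\ex^{-c/\eta}).
\end{equation}
On $B_4$ we have $P=\Phi^{\oG+F}=\Phi^{\oG}\circ\Phi^{\tilde F}$, where $\tilde F(\cdot,\tau)=F(\Phi^{\tau\oG}(\cdot),\tau)$.

Let $\varphi_0$ be a fixed smooth function with compact support in $B_4$, equal to $1$ on $B_3$. Put $F^\sharp(\zeta,\tau)=-\varphi_0(\zeta)\tilde F(\zeta,1-\tau)$. On $B_2$, the map $\Phi^{F^\sharp}$ is the inverse of $\Phi^{\tilde F}$. Hence
\begin{equation}\label{eq:corr}
P\circ\Phi^{F^\sharp}=\Phi^{\oG}\qquad\text{on } B_2 .
\end{equation}
For $k\in\Z$, define on $\A^n$
\[ F^{(k)}=\delta^2F^\sharp\circ\kappa_\delta^{-1}\circ\cS^{-k}, \]
extended by zero. Its flow is conjugate to that of $F^\sharp$ by $\cS^k\circ\kappa_\delta$. Its support lies within $q^{-36}$ of $\cS^k\xi_0$. By Theorem~\ref{thD}(i), this support does not meet the $q^{-2}$-neighbourhood of $\xi_s$ unless $s=kq^2$.

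Finally, let $\varrho_n=(2n)^{-1/4}$. Since $|\zeta|^4/(8n)\le\cH\le|\zeta|^4/8$ on $\R^{2n}$,
\begin{equation}\label{eq:gap}
\cH\le\frac1{16n}\ \text{ on } B_{\varrho_n},\qquad \cH\ge\frac1{8n}\ \text{ outside } B_1 .
\end{equation}
In parts (i) and (iii) the wandering domain will be $\cW=\kappa_\delta(B_{\varrho_n})$. Its capacity is at least $\pi\varrho_n^2\delta^2$, which suffices by \eqref{eq:delta}. It remains to choose $\widehat F$ and to check \eqref{eq:small} and \eqref{eq:crit}.

\subsection{Gevrey wandering balls: part (i)}

Take $\widehat F=\sum_{k\in\Z}F^{(k)}$. Then $\widetilde\Psi$ commutes with $\cS$. By \eqref{eq:corr} and the location of the supports, its return map on $B_2$ is $\Phi^{\oG}$, which preserves $\oG$. By \eqref{eq:aut} and \eqref{eq:gap}, the orbits of this map which start in $B_{\varrho_n}$ stay in $B_1$. Theorem~\ref{thD}(iii) then gives \eqref{eq:crit}.

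To obtain \eqref{eq:small}, choose $\varphi_0$ in the Gevrey class of exponent $\al'=(1+\al)/2$. Then $F^\sharp=O(\ex^{-c/\eta})$ in a fixed norm of exponent $\al'$. By Theorem~\ref{thD}(ii) and Cauchy's inequalities, $\|D^j\kappa_\delta^{-1}\|\le q^{43}\,j!\,(Cq^6)^{j-1}$ near the support of $F^{(0)}$, for all $j\ge1$. So (G3), with exponent $\al'$ and width $q^{-44}$, gives
\[ \sup\|D^j\widehat F\|\le C\ex^{-c/\eta}\,q^{44j}\,j!^{\al'}\qquad(j\ge0). \]
Therefore, with exponent $\al$,
\[ |\widehat F|_{\A^n,8\la_*}\le C\ex^{-c/\eta}\sum_{j\ge0}\frac{(8\la_*q^{44})^j}{j!^{(\al-1)/2}}\le C\exp\big(-c\,q^A+C'q^{88/(\al-1)}\big). \]
By the choice of $A$, this is $o(N^{-2})$, and (G2) gives \eqref{eq:small}. \qed

\subsection{Analytic wandering balls: part (iii)}

Let $k_0\ge4(R_0+2)$ be a large integer, depending only on $n,L,R_0$. Consider first the smooth Hamiltonian $\widehat F_0=\sum_{k\ge k_0}F^{(k)}$. For $k\ge0$, the $k$th return map of $\Psi\circ\Phi^{\widehat F_0}$ goes from the chart $\cS^k\circ\kappa_\delta$ to the chart $\cS^{k+1}\circ\kappa_\delta$. On $B_2$, it equals $P$ for $k<k_0$ and $\Phi^{\oG}$ for $k\ge k_0$. It changes $\eta^{-1}\oG$ by $O(\ex^{-c/\eta})$ in the first case and preserves it in the second.

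We now smooth $\widehat F_0$, with $p$ fixed. Let $\varsigma>0$. Let $F_*^{(k)}$ be the convolution of $F^{(k)}$, lifted to $\R^{2n}$, with the kernel $(4\pi t_k)^{-n}\ex^{-x\cdot x/(4t_k)}$. It is an entire function of $x=(\theta,r)$, periodic in $\theta$. If $t_k$ is small enough then, uniformly in $\tau$,
\begin{align*}
|D(F_*^{(k)}-F^{(k)})|&\le2^{-k}\varsigma\,\ex^{-|r|} &&\text{on } \A^n,\\
|F_*^{(k)}|&\le2^{-k}\varsigma &&\text{on } \{|\operatorname{Im}x|\le k/4,\ |\operatorname{Re}r|\le k/4\}.
\end{align*}
The first bound holds because $F^{(k)}$ is smooth with compact support and the kernel is Gaussian. For the second, note that $\operatorname{Re}x$ is at distance at least $k/2$ from any point $x'$ of the support. The modulus of the kernel at $x-x'$ is
\[ (4\pi t_k)^{-n}\exp\frac{|\operatorname{Im}x|^2-|\operatorname{Re}x-x'|^2}{4t_k}, \]
and its integral over the support tends to $0$ with $t_k$.

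Take $\widehat F=\sum_{k\ge k_0}F_*^{(k)}$. The series converges locally uniformly on $\C^{2n}$, and its gradient is bounded on $\A^n$. So $\widetilde\Psi$ is a real-analytic exact symplectic diffeomorphism of $\A^n$. For $k_0$ large and $\varsigma$ small, the second bound and Cauchy's inequalities give \eqref{eq:small}.

By the first bound, $|D(\widehat F-\widehat F_0)|\le\varsigma\ex^{-|r|}$. The map $\Psi$ and the vector field of $\widehat F_0$ are globally Lipschitz. Hence replacing $\widehat F_0$ by $\widehat F$ moves the first $q^2$ iterates of a point of $\cS^k\kappa_\delta(B_2)$ by at most $C_p\varsigma\ex^{-k}$, where $C_p$ does not depend on $k\ge0$ or on $\varsigma\le1$.

As long as the successive returns of a point of $B_{\varrho_n}$ stay in $B_1$, the next one lies in $B_2$, and the total change of $\eta^{-1}\oG$ up to that return is at most
\[ Ck_0\ex^{-c/\eta}+C_p'\,\varsigma\sum_{k\ge0}\ex^{-k}. \]
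This is less than $1/(32n)$ if $p$ is large and $\varsigma$ is then chosen small. By \eqref{eq:aut} and \eqref{eq:gap}, the returns stay in $B_1$ forever. So \eqref{eq:crit} holds, and the proof of Theorem~\ref{thC} is complete. \qed

\appendix
\section{Calculus with Gevrey norms}

Let $U$ be an open subset of a $d$-dimensional product of circles and lines, with the Euclidean metric. For a smooth function $f$ on $U$, possibly vector-valued, let $\|D^mf\|$ be the multilinear operator norm of its $m$th derivative. Set
\[ |f|_{U,\la}=\sum_{m\ge0}\frac{\la^m}{m!^\al}\sup_U\|D^mf\|, \]
and let $|f|^*_{U,\la}$ be the same sum restricted to $m\ge1$. The following facts are standard in substance. See \cite[Appendix~A]{MS02}, and \cite{BF} for the approach by majorant series.

\begin{lemma}\
\begin{itemize}
\item[(G0)] For scalar $f$, one has $|f|_{U,L^\al}\le\|f\|_{\al,L}\le|f|_{U,(dL)^\al}$, the middle norm being taken on $U$.
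\item[(G1)] $|fg|_{U,\la}\le|f|_{U,\la}|g|_{U,\la}$ for any bilinear product of norm at most $1$.
\item[(G2)] $|f|^*_{U,\la}\le\la|Df|_{U,\la}$, and $|Df|_{U,(1-\sigma)\la}\le C(\al)\,\sigma^{-\al}\la^{-1}|f|_{U,\la}$ for $0<\sigma<1$.
\item[(G3)] If $\phi\colon U'\to U$ and $|\phi|^*_{U',\la'}\le\la$, then $|f\circ\phi|_{U',\la'}\le|f|_{U,\la}$. The condition on the norm holds in particular when $\la'+|\phi-\Id|_{U',\la'}\le\la$.
\item[(G4)] Let $X$ be a vector field, possibly time-dependent, with $|X|_{U,\la}\le\xi<\la-\la'$ at all times, and let $U'\subset U^{-\xi}$. For $|s|\le1$, its flow $\phi^s$ maps $U'$ into $U$, and
\[ |\phi^s-\Id|_{U',\la'}\le\xi,\qquad |D\phi^s|_{U',\la'}\le\exp\big(\sup|DX|_{U,\la}\big). \]
\item[(G5)] Let $U$ be the product of a torus with an open set, and let $f_{[l]}$ be the term of index $l$ in the Fourier series of $f$. Then $|f_{[l]}|_{U,\la}\le|f|_{U,\la}$. For $l\neq0$ and $k\ge1$,
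\[ |f_{[l]}|_{U,\la/2}\le C(\al,k)\,(\la|l|)^{-k}|f|_{U,\la}. \]
\end{itemize}
\end{lemma}

\begin{proof}
(G0) Use $\|D^mf\|\le\sum_{|\ell|=m}\frac{m!}{\ell!}|\partial^\ell f|$ with $\ell!\le m!$ for the first inequality. Use $\sum_{|\ell|=m}\ell!^{-\al}\le(d^m/m!)^\al$ for the second.

(G1) This is Leibniz's rule together with $\binom mj\le\binom mj^\al$.

(G2) Compare the series term by term, using $(m+1)^\al(1-\sigma)^m\le C(\al)\sigma^{-\al}$.

(G3) If $m_1+\dots+m_j=m$ and all $m_i\ge1$, then $j!\,m_1!\cdots m_j!\le m!$, because at least $j!$ words contain each letter $i$ exactly $m_i$ times. Fa\`a di Bruno's formula therefore gives, for $m\ge1$,
\[ \frac{\|D^m(f\circ\phi)\|}{m!^\al}\le\sum_{j=1}^m\frac{\sup\|D^jf\|}{j!^\al}\sum_{\substack{m_1+\dots+m_j=m\\ m_i\ge1}}\ \prod_{i=1}^j\frac{\|D^{m_i}\phi\|}{m_i!^\al}. \]
Multiply by $\la'^m$ and sum. The same proof works when the norms of $\phi$ and $f\circ\phi$ are both truncated at a finite order.

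(G4) Let $n_k(s)$ be the norm of $\phi^s-\Id$ truncated at order $k$. It is finite and continuous in $s$, and $n_k(0)=0$. As long as $n_k\le\la-\la'$, the integral equation of the flow and the truncated form of (G3) give $n_k(s)\le|s|\xi$. By continuity this holds for all $|s|\le1$, and we let $k\to\infty$. The second bound follows in the same way from the variational equation, (G1), (G3) and Gronwall's lemma.

(G5) The function $f_{[l]}$ is an average of translates of $f$ with weights of modulus $1$, which gives the first bound. For the second, integrate by parts $k$ times in the direction $l/|l|$ and use (G2).
\end{proof}

\end{document}
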